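\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[section]
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\nba}{{\sc nba}}

\begin{document}

\title{The Approximation Threshold of Minimum Congestion\\ Single-Sink Unsplittable Flow is Five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study congestion minimisation for single-sink unsplittable flow. Each demand must travel along one path to a common sink, and we seek the smallest factor by which the edge capacities must be multiplied to accommodate all of the paths. For arbitrary demands and capacities, the best known guarantee is the factor $5$ obtained by Dinitz, Garg and Goemans in 1999. To our knowledge, no lower bound above $2$ was known.

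We prove that the factor $5$ is optimal. For every $\epsilon>0$, it is NP-hard to distinguish instances that can be routed within the capacities from instances that require congestion greater than $5-\epsilon$. This holds in directed acyclic graphs and in undirected graphs, even when the demands and capacities are integers bounded by a function of $\epsilon$. We also show, unconditionally, that the natural linear relaxation has integrality gap exactly $5$.

Our starting point is the idea of Shepherd and Vetta that capacities act as priorities, so that thin edges can confine each demand to a canonical path. Congestion weakens this effect, since a demand can then cross an edge much thinner than itself. We restore it by replacing thin edges with hard instances of the problem itself. Each replacement sharpens the priorities, and the process can be continued for any congestion below $5$.
\end{abstract}

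\section{Introduction}
In this paper we determine the approximability of the {\em minimum congestion single-sink unsplittable flow} problem. The input is a directed or undirected graph with edge capacities $u(e)>0$, a sink $t$, and a collection of demands. Demand $i$ has a source $s_i$ and a size $d_i>0$. A {\em routing} assigns to each demand a simple path from its source to $t$. The {\em load} of an edge is the total size of the demands that use it, in either direction if the graph is undirected. The {\em congestion} of a routing is the largest ratio of load to capacity, and the goal is to minimise it. Many papers use a single source rather than a single sink; reversing the paths turns one form into the other.

The problem has been studied in two regimes.
\begin{itemize}
\item {\tt No Bottleneck}: Every demand fits on every edge, that is, $d_{max}\le u_{min}$. This is the {\em no-bottleneck assumption} (\nba).
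\item {\tt Arbitrary Demands}: No relation between sizes and capacities is assumed.
\end{itemize}
Our subject is the second regime, which is the unrestricted problem.

\subsection{Previous Work}
Kleinberg \cite{Kle96} introduced the problem and gave constant factor algorithms under the \nba. Kolliopoulos and Stein \cite{KS02} improved these, and obtained the factor $3+2\sqrt2$ for arbitrary demands. Dinitz, Garg and Goemans \cite{DGG99} then showed that any fractional single-sink flow can be made unsplittable while adding at most $d_{max}$ to each load. This gives the factor $2$ under the \nba. Applied separately to classes of demands of similar size, it gives the following.

\begin{thm}[\cite{DGG99}]\label{thm:five}
There is a $5$-approximation algorithm for minimum congestion single-sink unsplittable flow with arbitrary demands.
\end{thm}

We know of no improvement since. Recent work has concentrated on extending the additive rounding theorem; see, for example, \cite{DMS26}.

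The known lower bounds are far smaller. The scheduling reduction of Lenstra, Shmoys and Tardos \cite{LST90} gives $\frac32$, even under the \nba. Skutella \cite{Sku02} proved a bound of $\frac{1+\sqrt5}{2}$ for arbitrary demands. Erlebach and Hall \cite{EH04} proved a bound of $2-\epsilon$ when a cost budget must also be met; see also \cite{BKS05}. We are not aware of any earlier bound above $2$. Super-constant hardness is known when each demand has its own sink \cite{CN06,CGKT07}, but Theorem~\ref{thm:five} shows that it cannot extend to a common sink.

The closest work in method is that of Shepherd and Vetta \cite{SV15}. They consider the problem of routing as many demands as possible {\em within} the capacities, and prove polynomial hardness for a single sink. Their key observation is that, without the \nba, a capacity behaves like a priority: a demand cannot use an edge thinner than itself. They use this to force the demands along canonical paths in a half-grid, and replace each crossing by an NP-hard gadget. Their sizes and capacities can be taken in $[1,1+\Delta]$ for tiny $\Delta$, so these priorities vanish once congestion $1+\Delta$ is tolerated. They study congestion minimisation only for confluent flows.

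\subsection{Our Results}
We show that Theorem~\ref{thm:five} cannot be improved. We first treat acyclic graphs.

\begin{thm}\label{thm:dag}
For every $\epsilon>0$, it is NP-hard to distinguish single-sink instances in directed acyclic graphs that have a routing of congestion at most $1$ from those in which every routing has congestion greater than $5-\epsilon$.
\end{thm}

In an undirected graph the demands have many more ways to cheat. Nevertheless, the same bound holds.

\begin{thm}\label{thm:undirected}
For every $\epsilon>0$, it is NP-hard to distinguish single-sink instances in undirected graphs that have a routing of congestion at most $1$ from those in which every routing has congestion greater than $5-\epsilon$.
\end{thm}

In both theorems the sizes and capacities can be taken to be integers bounded by a function of $\epsilon$. Thus, unless $P=NP$, the best approximation ratio is exactly $5$, for directed and for undirected graphs.

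Our construction also settles the quality of the natural relaxation. Let $\lambda^*$ be the least $\lambda$ for which the demands can be routed {\em fractionally} with congestion at most $\lambda$, where demand $i$ may use only edges with $\lambda u(e)\ge d_i$.

\begin{cor}\label{cor:gap}
The supremum of the ratio between the optimal congestion and $\lambda^*$ is $5$, even in directed acyclic graphs.
\end{cor}

Here is where the constant comes from. Suppose we have a gadget that admits a demand of size $y$ in the YES case, and rejects every demand of size at least $\rho y$ in the NO case. Against congestion below $5$, a single edge does this with $\rho=5$. Using such gadgets as priorities, we force demands of sizes $\theta,\theta/\rho,\theta/\rho^2,\dots$ onto a common edge of capacity $u$, along with almost $u$ units of tiny demands. For $\theta=\rho' u$, the congestion of that edge is roughly
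\[
1+\rho'\cdot\frac{\rho}{\rho-1}.
\]
Since $\rho^2/(\rho-1)\ge4$, this is at least about $5$ even when $\rho'$ is slightly smaller than $\rho$. We have therefore built a gadget with a better ratio $\rho'$. After a bounded number of repetitions the ratio is $1$, and the gadget rejects the very demand it was built to carry.

Besides \cite{SV15}, we draw on several earlier ideas. Nesting the choices of one demand inside a path of another comes from the integrality gap of Leighton, Rao and Srinivasan \cite{LRS98} and the hardness proof of Chuzhoy and Naor \cite{CN06}. The source of NP-hardness is a theorem of Guruswami and Lee \cite{GL18}. The expression $\rho^2/(\rho-1)$ is familiar from doubling arguments in online algorithms \cite{CK06}.

\subsection{Overview of Paper}
Section~\ref{sec:rainbow} describes the colouring problem behind our reductions and the nested path system they share. Section~\ref{sec:dag} proves Theorem~\ref{thm:dag}, and Section~\ref{sec:undirected} proves Theorem~\ref{thm:undirected}. In Section~\ref{sec:upper} we recall the proof of the matching upper bound and derive Corollary~\ref{cor:gap}.

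\section{The Rainbow Colouring Problem}\label{sec:rainbow}
Our reductions start from the following result.

\begin{thm}[Guruswami and Lee \cite{GL18}]\label{thm:gl}
Fix integers $Q,k,c\ge2$. Given a $Qk$-uniform hypergraph, it is NP-hard to distinguish the following cases.\\
(i) The vertices can be coloured with $k$ colours so that every hyperedge has at least $Q-1$ vertices of each colour.\\
(ii) Every colouring with $c$ colours leaves some hyperedge monochromatic.
\end{thm}

Given $\epsilon>0$, fix an integer $p>10$ with $10/p\le\epsilon$. The following constants are used throughout:
\begin{gather*}
\eta=1/p,\qquad \alpha=5-10\eta,\qquad L=p^2,\qquad M=5^{L+1},\\
k=p(L+2),\qquad K=k^2,\qquad K'=(k-L-1)(k-1).
\end{gather*}
Note that $\alpha\ge5-\epsilon$ and $K'/K\ge1-(L+2)/k=1-\eta$.

We apply Theorem~\ref{thm:gl} with $Q=k$ and $c=L+2$. Let $H$ be the resulting $K$-uniform hypergraph. Call it a YES-instance in case (i) and a NO-instance in case (ii). We write a hyperedge as a tuple $e=(e_1,\dots,e_K)$ and call $1,\dots,K$ its {\em positions}.

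\subsection{Nested Systems}
A {\em nested system} over $H$ consists of {\em jobs} and {\em segments}, arranged in levels $0,1,\dots,L+1$. Every segment is labelled by a vertex of $H$. The levels are built in order.
\begin{itemize}
\item Level $0$ has one job for each hyperedge $e$. This job owns one segment for each position $i$, labelled $e_i$.
\item Level $j\ge1$ has one job for each tuple $(e;S_1,\dots,S_K)$ in which $e$ is a hyperedge and each $S_i$ is a level $j-1$ segment labelled $e_i$. For each position $i$, this job owns one or more new segments. They are labelled $e_i$ and their {\em parent} is $S_i$.
\end{itemize}
The number of segments per position will be specified in each construction. If it is polynomially bounded, then so is the size of the system, because $K$ and $L$ are constants. Observe that a segment has the same label as all of its ancestors.

We realise the system as a graph, called the {\em spine}. Let $H$ have $N$ hyperedges and take nodes $c_0,\dots,c_N$. The level $0$ segments of the $r^{th}$ hyperedge are $K$ internally disjoint paths from $c_{r-1}$ to $c_r$. Every other segment is a subpath of its parent that has at least one edge and avoids the parent's two ends. Segments with the same parent are node-disjoint, except that in Section~\ref{sec:undirected} they come in pairs sharing an end. Each segment at level $L+1$ is a single edge. The other segments are made long enough to contain their children.

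Suppose $H$ is a YES-instance, and fix a colouring $\chi$ as in (i), with colours $0,\dots,k-1$. For each job at a level $j\le L$, choose a {\em home position} $i$ with $\chi(e_i)=j$. For each job at level $L+1$, choose $K'$ home positions with $\chi(e_i)>L$. These choices exist because every colour occurs at least $k-1$ times in $e$. A {\em home segment} is a segment at a home position of its job.

\begin{claim}\label{cl:home}
If $H$ is a YES-instance, then the home segments are pairwise edge-disjoint.
\end{claim}
\pf Distinct segments of the same level are always edge-disjoint. Home segments of different levels have labels of different colours, so they lie in different level $0$ segments. \qed

For a NO-instance, on the other hand, all of the levels must overlap somewhere.

\begin{lemma}\label{lem:stack}
Let $H$ be a NO-instance. Suppose every job at levels $0,\dots,L$ selects one of its segments. Then there is a job at level $L+1$ such that all ancestors of all its segments are selected.
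\end{lemma}
\pf Call a segment {\em full} if it and all of its ancestors are selected. For $0\le j\le L$, let $T_j$ be the set of labels of full level $j$ segments, and put $T_{-1}=V(H)$. Then $T_{-1}\supseteq T_0\supseteq\dots\supseteq T_L$.

We claim that $T_{j-1}\setminus T_j$ contains no hyperedge. Take a hyperedge $e$ inside $T_{j-1}$. If $j=0$, its job selects a segment, and this segment is full. If $j\ge1$, choose for each $i$ a full level $j-1$ segment $S_i$ labelled $e_i$. The job $(e;S_1,\dots,S_K)$ selects a child of some $S_i$, and this child is full. In either case some $e_i$ lies in $T_j$, which proves the claim.

The $L+1$ sets $T_{j-1}\setminus T_j$, together with $T_L$, give a colouring of $H$ with $L+2$ colours. Some hyperedge $e$ is monochromatic, and by the claim it lies in $T_L$. Choose full level $L$ segments $S_i$ labelled $e_i$. The job $(e;S_1,\dots,S_K)$ is as required. \qed

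\section{Hardness in Directed Acyclic Graphs}\label{sec:dag}
The proof of Theorem~\ref{thm:dag} has two parts.

(1) We define a {\em filter}, which plays the role of a thin edge. It has a {\em width}, which is a size that it admits for a YES-instance. It also has a {\em threshold}, and for a NO-instance it rejects every size from the threshold upwards.

(2) We attach filters to the ends of the segments of a nested system, so that no demand can leave its segment early. The result is a new filter whose threshold is closer to its width. We repeat until the two are equal.

\subsection{Filters}
For $g=0,1,\dots,4p$, let
\[
\rho_g=5-g\eta .
\]
Thus $\rho_0=5$ and $\rho_{4p}=1$. A gadget of {\em generation} $g$ and threshold $\theta$ will have width $\theta/\rho_g$.

A filter is a capacitated acyclic digraph with a sink $t$, an {\em entrance} $a$ that has no incoming arcs, and some {\em internal} demands located at other nodes.

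\begin{lemma}\label{lem:filter}
For every $0\le g\le4p$ and rational $\theta>0$, one can construct from $H$ in polynomial time a filter $F_g(\theta)$ with the following properties.\\
(a) If $H$ is a YES-instance, then the internal demands and an extra demand of size $\theta/\rho_g$ at $a$ can be routed with congestion at most $1$.\\
(b) If $H$ is a NO-instance, then every routing of the internal demands and an extra demand of size at least $\theta$ at $a$ has congestion greater than $\alpha$.
\end{lemma}

We use induction on $g$. The filter $F_0(\theta)$ is a single arc from $a$ to $t$ of capacity $\theta/5$, with no internal demands. It satisfies (b) because $\alpha<5$.

For $g\ge1$, we use the following sizes, both here and in Section~\ref{sec:undirected}:
\begin{equation}\label{eq:sizes}
u=\frac{\theta}{\rho_g},\qquad y_j=\frac{\theta}{\rho_{g-1}^{\,j}}\quad(0\le j\le L),\qquad \sigma=\frac uM .
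\end{equation}
In particular, a gadget of generation $g-1$ and threshold $y_{j-1}$ has width $y_j$.

\begin{claim}\label{cl:sizes}
We have $\theta=y_0\ge u>y_1>\dots>y_L>\alpha\sigma$. Moreover,
\[
\sum_{j=0}^L y_j+\frac{K'}{K}\,u>\alpha u .
\]
\end{claim}
\pf Write $\rho=\rho_{g-1}$, so $1\le\rho_g<\rho\le5$. This gives $y_0\ge u>y_1>\dots>y_L$, and also $y_L\ge u/5^L=5\sigma>\alpha\sigma$.

Next, $\rho\ge1+\eta$, so $\rho^{L+1}\ge1+(L+1)\eta\ge1/\eta$. We also have $\rho_g=\rho-\eta\ge(1-\eta)\rho$. Finally, $\rho^2/(\rho-1)\ge4$ because $(\rho-2)^2\ge0$. Hence
\[
\frac1u\sum_{j=0}^Ly_j=\rho_g\cdot\frac{\rho}{\rho-1}\left(1-\rho^{-(L+1)}\right)\ge(1-\eta)^2\frac{\rho^2}{\rho-1}\ge4-8\eta .
\]
Adding $K'/K\ge1-\eta$ gives at least $5-9\eta$, which exceeds $\alpha$. \qed

\subsection{The Filter $F_g(\theta)$}
Take a nested system in which every job has exactly one segment per position. Direct the spine from $c_0$ towards $c_N$ and give each of its arcs capacity $u$. The entrance is $a=c_0$. Add an arc of capacity $u$ from $c_N$ to $t$.

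Each job at a level $j\ge1$ receives a new source node. This node has an arc of capacity $u$ to the first node of each of the job's $K$ segments. The demands and exits depend on the level.
\begin{itemize}
\item If $1\le j\le L$, the source holds one demand of size $y_j$. For each segment of the job we add a private copy of $F_{g-1}(y_{j-1})$, with its internal demands. The entrance of the copy is the last node of the segment, and its sink is $t$. We call it a {\em level $j$ exit}.
\item If $j=L+1$, the source holds $K'M$ {\em tiny} demands, each of size $\sigma$. The last node of each segment of the job is joined to $t$ by $M$ parallel {\em thin} arcs, each of capacity $\sigma$.
\end{itemize}
The digraph is acyclic. It has polynomial size by induction, since $g\le4p$ is bounded.

\medskip\noindent{\bf Proof of Lemma~\ref{lem:filter}.}
Suppose $H$ is a YES-instance. Send the extra demand, of size $u$, along the home segments of level $0$ and on to $t$. Send the demand of each job at a level $1\le j\le L$ along its home segment and into the exit at its end. For each job at level $L+1$, send $M$ tiny demands through each of its $K'$ home segments, one per thin arc.

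By Claim~\ref{cl:home} and the inequality $y_j<u$ for $j\ge1$, no arc outside the exits is overloaded. A level $j$ exit has width $y_j$ and receives at most one outside demand, of size $y_j$. By induction it can route this demand along with its internal demands. This proves (a).

Now suppose $H$ is a NO-instance and, for a contradiction, that some routing as in (b) has congestion at most $\alpha$. The internal demands of an exit cannot leave it except at $t$, and the same holds for any demand that enters it. So, by induction, no demand of size at least $y_{j-1}$ enters a level $j$ exit from outside. By Claim~\ref{cl:sizes}, no demand of size at least $y_L$ uses a thin arc.

The extra demand has size at least $y_0$, so it can use neither an exit nor a thin arc. It therefore follows the spine from $c_0$ to $c_N$, and traverses one segment of every level $0$ job. Let that job select this segment.

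Next consider the demand of a job at a level $1\le j\le L$. Its first arc takes it to the first node of one of the job's segments. Any arc leaving this segment before its last node is thin or belongs to an exit of some level $j'>j$. Since $y_j\ge y_{j'-1}$, the demand can use no such arc. So it traverses the whole segment, and we let the job select this segment.

Take the level $L+1$ job given by Lemma~\ref{lem:stack}. Each of its $K'M$ tiny demands must use one of its $K$ segments, which are single arcs. One of these arcs therefore carries tiny demands of total size at least $K'M\sigma/K=uK'/K$. This arc lies in a selected segment of each level $0,\dots,L$. Hence it also carries the extra demand and demands of sizes $y_1,\dots,y_L$. By Claim~\ref{cl:sizes} its load exceeds $\alpha u$, a contradiction. \qed

The hardness result follows from the last generation.

\medskip\noindent{\bf Theorem~\ref{thm:dag}.} {\itshape For every $\epsilon>0$, it is NP-hard to distinguish single-sink instances in directed acyclic graphs that have a routing of congestion at most $1$ from those in which every routing has congestion greater than $5-\epsilon$.}

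\medskip\pf Take $F_{4p}(1)$ and add a demand of size $1$ at its entrance. As $\rho_{4p}=1$, both parts of Lemma~\ref{lem:filter} apply to this instance. The optimal congestion is at most $1$ for a YES-instance and greater than $\alpha\ge5-\epsilon$ for a NO-instance. Now apply Theorem~\ref{thm:gl}. \qed

All sizes and capacities come from a finite set of rationals that depends only on $p$, so they can be scaled to bounded integers. Parallel arcs can be removed by subdividing them.

\section{Hardness in Undirected Graphs}\label{sec:undirected}
Two things go wrong if we simply forget the directions. First, a demand can walk away from its segment in the wrong direction. This is easy to repair: we let it enter the spine at the common end of two segments.

Second, a large demand can leave the spine through the source of a smaller job, and return at another segment of that job. So the edges at each source must also be guarded. A filter is not suitable for this, because the job's own demand could use the filter's exits to reach $t$ without ever visiting the spine. We therefore redirect those exits to the job's source. Some internal demands of the guard then arrive at the source too. We carry them away through guards of earlier generations, which is why the recursion terminates.

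\subsection{Valves}
A {\em valve} is a capacitated undirected graph with three {\em terminals} $a,b,t$ and some internal demands located at non-terminal nodes. A specified subset of the internal demands are called {\em returning}. An {\em evacuation} assigns to each internal demand a simple path that starts at its source and stops at the first terminal it meets. A {\em passage} is a simple path between two distinct terminals, with no terminal in its interior.

\begin{lemma}\label{lem:valve}
For every $0\le g\le4p$ and rational $\theta>0$, one can construct from $H$ in polynomial time a valve $V_g(\theta)$ with the following properties.\\
(a) Every returning demand has size $\theta/\rho_h$ for some $h<g$.\\
(b) If $H$ is a YES-instance, then with congestion at most $1$ one can simultaneously send the returning demands to $a$, all other internal demands to $t$, and an extra demand of size $\theta/\rho_g$ between $a$ and $b$.\\
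(c) Let $H$ be a NO-instance. Suppose an evacuation, together with a passage carrying an extra demand of size $d$, has congestion at most $\alpha$. Then $d<\theta$. If $t$ is an end of the passage, then $d<\theta/\rho_g$.
\end{lemma}

The valve $V_0(\theta)$ is a single edge $ab$ of capacity $\theta/5$, with $t$ isolated and no internal demands. It clearly has all three properties.

\subsection{The Valve $V_g(\theta)$}
Let $g\ge1$, and define $u$, $y_j$ and $\sigma$ by (\ref{eq:sizes}). The valve is built on a spine whose edges have capacity $u$, with $a=c_0$ and $b=c_N$. At levels $j\ge1$, segments come in pairs with the same job and position. The two segments of a pair share one end, and their union is a path that we call a {\em track}. The shared node is the {\em midpoint} of the track. Distinct tracks with the same parent are node-disjoint.

We will attach copies of earlier valves, each with its internal demands. These are the {\em subvalves}. We write $a_W,b_W,t_W$ for the terminals of a subvalve $W$, and always identify $t_W$ with $t$.

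Consider a job at a level $1\le j\le L$. Give it a new source node $z$, holding one {\em principal} demand of size $y_j$. The job also has a list of {\em clients}. A client of {\em type} $h$ is a demand of size $y_{j-1}/\rho_h$. Initially the only client is the principal demand, which has type $g-1$. For each client, of type $h$ say, and for each position $i$, do the following.
\begin{itemize}
\item Create a track for this job at position $i$.
\item Add a copy $W$ of $V_h(y_{j-1})$ with $a_W=z$ and with $b_W$ the midpoint of the track. This is an {\em entry valve}. Append its returning demands to the list of clients.
\item At each of the two ends of the track add a copy $W$ of $V_h(y_{j-1})$, with $b_W$ equal to that end. Set $a_W=a$ if $j=1$, and $a_W=t$ if $j\ge2$. These are {\em exit valves}.
\end{itemize}
By property (a), the clients appended while processing a client of type $h$ have types smaller than $h$. So the process stops, and as $g$ is bounded it creates polynomially many clients. All the subvalves just added are said to have level $j$. Each has threshold $y_{j-1}$ and width $y_{j-1}/\rho_h\le y_j$.

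A job at level $L+1$ has one track per position, consisting of two edges. Its source holds $2K'M$ tiny demands of size $\sigma$. The source is joined to the midpoint of each track by $2M$ parallel thin edges. Each end of each track is joined to $t$ by $M$ parallel thin edges. Every thin edge has capacity $\sigma$.

The returning demands of $V_g(\theta)$ are the clients of the level $1$ jobs, together with the returning demands of the level $1$ exit valves. Since $y_0=\theta$, property (a) holds. The construction has polynomial size, by induction on $g$ and then on the level.

\begin{claim}\label{cl:valveyes}
The valve $V_g(\theta)$ satisfies (b).
\end{claim}
\pf Send the extra demand along the home segments of level $0$. Inside every subvalve $W$, use the routing given by (b). It takes the returning demands of $W$ to $a_W$ and the others to $t$. It also leaves room for one demand, of size equal to the width of $W$, between $a_W$ and $b_W$.

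Every client of a job has now reached the job's source $z$. Send it through its own entry valve for the home position, along one segment of the corresponding track, and through the exit valve at the end of that segment. Both valves have width equal to the size of the client, and no other outside demand uses them. The client arrives at $a$ if the job has level $1$, and at $t$ otherwise. The returning demands of the exit valves arrive at $a$ or $t$ by the same rule.

For each job at level $L+1$, send $2M$ tiny demands to the midpoint of each of its $K'$ home tracks. From there send $M$ in each direction and on to $t$. Each thin edge is used at most once.

Every demand ends where (b) requires. Clients have size less than $u$, so by Claim~\ref{cl:home} no spine edge has load greater than $u$. Any walk that is not simple can be shortened without increasing a load. \qed

\begin{claim}\label{cl:valveno}
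The valve $V_g(\theta)$ satisfies (c).
\end{claim}
\pf Take an evacuation and a passage $P$ carrying size $d$, with joint congestion at most $\alpha$.

Let $W$ be a subvalve of level $j$. Truncating the paths of its internal demands at the first terminal of $W$ gives an evacuation of $W$. Any other path that uses an edge of $W$ does so within a passage of $W$. This is because the path is simple and neither of its ends is a non-terminal node of $W$. By induction and Claim~\ref{cl:sizes}, we obtain three rules. The first two apply to demands that are not internal to $W$.
\begin{itemize}
\item[(R1)] A demand of size at least $y_{j-1}$ uses no edge of $W$.
\item[(R2)] A demand of size at least $y_j$ uses no passage of $W$ with an end at $t_W$.
\item[(R3)] A demand of size at least $y_L$ uses no thin edge.
\end{itemize}

We begin with the second assertion of (c). Suppose that $P$ ends at $t$ and $d\ge u$, so that $d>y_1$. By (R3), the last edge of $P$ lies in a subvalve $W$. By (R1), $W$ has level $1$. Then neither $a_W$ nor $b_W$ has been identified with $t$. So $P$ finishes with a passage of $W$ ending at $t_W$, contrary to (R2).

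For the first assertion, suppose that $d\ge\theta=y_0$. By (R1) and (R3), $P$ uses only spine edges. Hence it joins $a$ and $b$ and traverses one segment of every level $0$ job. Let that job select this segment.

Next consider the principal demand of a job at a level $1\le j\le L$. It has size $y_j$ and starts at the job's source $z$. Its path begins with a passage of one of the job's entry valves $W$. By (R2), this passage ends at the midpoint $b_W$. The path cannot then re-enter $W$: it has already visited $a_W=z$, and (R2) again excludes $t_W$. So it continues along one of the two segments of the track. Every non-spine edge at an interior node of this segment is thin or belongs to a subvalve of level greater than $j$. By (R1) and (R3), the demand can use none of them. It therefore traverses the entire segment, and we let the job select this segment.

Take the level $L+1$ job given by Lemma~\ref{lem:stack}. Each of its $2K'M$ tiny demands moves from the source to the midpoint of a track. As its path is simple, it must next use one of the two edges of that track. So one of these $2K$ edges carries tiny demands of total size at least $uK'/K$. This edge lies in a selected segment of each level $0,\dots,L$. Thus it also lies on $P$ and carries principal demands of sizes $y_1,\dots,y_L$. By Claim~\ref{cl:sizes} its load exceeds $\alpha u$, a contradiction. \qed

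This completes the induction, and with it the proof of Lemma~\ref{lem:valve}.

\medskip\noindent{\bf Theorem~\ref{thm:undirected}.} {\itshape For every $\epsilon>0$, it is NP-hard to distinguish single-sink instances in undirected graphs that have a routing of congestion at most $1$ from those in which every routing has congestion greater than $5-\epsilon$.}

\medskip\pf Take $V_{4p}(1)$, identify $a$ with the sink $t$, and add a demand of size $1$ at $b$. For a YES-instance, Lemma~\ref{lem:valve}(b) routes every demand to the sink with congestion at most $1$.

For a NO-instance, consider any routing. Truncating the paths of the internal demands at their first terminal gives an evacuation. The path of the added demand is a passage from $b$ to $a$ or $t$, and it carries size $d=1=\theta$. By Lemma~\ref{lem:valve}(c), the congestion exceeds $\alpha\ge5-\epsilon$. Now apply Theorem~\ref{thm:gl}. \qed

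As before, the numbers can be scaled to bounded integers and parallel edges can be subdivided.

\section{The Matching Upper Bound and the Integrality Gap}\label{sec:upper}
For completeness, we recall how Theorem~\ref{thm:five} follows from the rounding theorem of Dinitz, Garg and Goemans. Nothing in this derivation is new, but we need the fact that it compares the solution with $\lambda^*$.

\begin{thm}[\cite{DGG99}]\label{thm:dgg}
Let $x$ be a fractional flow in a digraph that sends all demands to a common sink. In polynomial time one can find a routing, using only arcs with $x(e)>0$, in which each arc $e$ has load at most $x(e)+d_{max}$.
\end{thm}

\noindent{\bf Proof of Theorem~\ref{thm:five}.}
Clearly $\lambda^*$ is at most the optimal congestion. The sets of permitted edges change only when $\lambda$ passes a ratio $d_i/u(e)$. So $\lambda^*$ and a corresponding fractional routing can be found by solving polynomially many linear programs.

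For each integer $j$, let $x_j$ be the total flow of the demands with sizes in $(2^{j-1},2^j]$. In an undirected graph, cancel opposite flows so that $x_j$ uses each edge in one direction only. Apply Theorem~\ref{thm:dgg} to each nonzero $x_j$ separately.

Fix an edge $e$, and let $J$ be the largest integer with $2^{J-1}<\lambda^*u(e)$. Then $x_j(e)=0$ for all $j>J$. Hence the load of $e$ is at most
\[
\sum_j x_j(e)+\sum_{j\le J}2^j\le\lambda^*u(e)+2^{J+1}<5\lambda^*u(e).
\]
\qed

\noindent{\bf Corollary~\ref{cor:gap}.} {\itshape The supremum of the ratio between the optimal congestion and $\lambda^*$ is $5$, even in directed acyclic graphs.}

\medskip\pf We have just seen that the ratio is at most $5$. For the lower bound, let $H$ be the complete $K$-uniform hypergraph on $(L+2)(K-1)+1$ vertices. It is a NO-instance by the pigeonhole principle. So the instance built in the proof of Theorem~\ref{thm:dag} has optimal congestion greater than $\alpha$.

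To show that $\lambda^*\le1$, we prove the following by induction on $g$. The internal demands of $F_g(\theta)$ and an extra demand of size $\theta/\rho_g$ have a fractional routing of congestion at most $1$, in which no demand uses an arc of capacity smaller than its size. This is trivial for $g=0$.

For $g\ge1$, split the extra demand evenly among the $K$ segments of each level $0$ job. Split the demands of every other job evenly among its $K$ segments, and spread the tiny demands evenly over the thin arcs. A spine arc lies in at most one segment of each level. Its load is therefore at most $(L+1+K')u/K$, which is at most $u$ because $K-K'\ge(L+1)k$. The arcs leaving the sources, the thin arcs and the arc from $c_N$ to $t$ are also within capacity. Each exit receives a $1/K$ fraction of one demand, of size equal to its width, and is handled by induction.

Since $\alpha\to5$ as $p\to\infty$, the corollary follows. \qed

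\section{Conclusion}
The approximation threshold for arbitrary demands is $5$, in both directed and undirected graphs. Our instances depend on thin edges and so say nothing about the \nba, where the threshold still lies between $\frac32$ and $2$. It would also be interesting to settle the version with a hard cost budget. Our lower bound of $5$ applies to it, while the algorithm of Skutella \cite{Sku02} achieves $3+2\sqrt2$.

\end{document}
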